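\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\mcl}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Analyticity of the Parisi formula]{The Sherrington--Kirkpatrick model has exactly one phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

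\begin{abstract}
We study the regularity of the limit free energy of mean-field spin glasses with Ising spins. This limit is given by the Parisi formula, and it is known to be continuously differentiable in the temperature.

We prove that the free energy of the Sherrington--Kirkpatrick model without external field is real analytic at every positive temperature except the critical one, where the transition is exactly of third order. More generally, we show that the free energy of a mixed $p$-spin model is real analytic wherever the Parisi measure keeps a fixed finite shape.

The proof views the free energy as the Fenchel--Moreau dual of a concave functional on measures. We show that this duality holds with a quadratic remainder, which controls changes of density and displacements of atoms at the same time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preamble}
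Let $\xi(r)=\sum_{p\ge2}c_pr^p$ be a nonzero entire function with $c_p\ge0$. Let $(H_N(\sigma))_{\sigma\in\{-1,1\}^N}$ be the centered Gaussian field with covariance $\E[H_N(\sigma)H_N(\tau)]=N\xi(\sigma\cdot\tau/N)$. For $\beta>0$ and $h\in\R$, the limit free energy is
\begin{equation*}
F(\beta,h)=\lim_{N\to+\infty}\frac1N\E\log\bigg(2^{-N}\sum_{\sigma}\exp\Big(\beta H_N(\sigma)+h\sum_{i=1}^N\sigma_i\Big)\bigg).
\end{equation*}
The Sherrington--Kirkpatrick (SK) model is the case $\xi(r)=r^2/2$. We write $\mcl P(K)$ for the set of probability measures on $K$. The following formula was predicted in \cite{parisi} and proved in \cite{guerra,talagrand,panchenko}. The uniqueness of the minimizer is from \cite{ACunique}.

\begin{theorem}[\cite{guerra,talagrand,panchenko,ACunique}]\label{t.parisi}
We have
\begin{equation}\label{e.parisi}
F(\beta,h)=\min_{\pi\in\mcl P([0,1])}\left\{\Phi^\pi(0,h)-\frac{\beta^2}{2}\int_0^1q\,\xi''(q)\,\pi([0,q])\,\d q\right\},
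\end{equation}
where $\Phi^\pi(1,y)=\log\cosh y$ and
\begin{equation*}
\partial_q\Phi^\pi+\frac{\beta^2\xi''(q)}2\Big(\partial_y^2\Phi^\pi+\pi([0,q])(\partial_y\Phi^\pi)^2\Big)=0 .
\end{equation*}
The minimum is reached at a unique measure $\pi_{\beta,h}$, called the Parisi measure.
\end{theorem}

A \emph{phase transition} is a point at which the free energy fails to be real analytic. For the SK model, $F(\beta,0)=\beta^2/4$ when $\beta\le1$ \cite{ALR}, and a transition occurs at $\beta=1$. In the physics literature this transition is of third order and is the only one; see for instance the expansions and numerical solutions in \cite{SD,CR}. Other models are predicted to have a second transition at a lower temperature \cite{gardner}, so the absence of further transitions cannot follow from the form of \eqref{e.parisi} alone.

The rigorous results on regularity are much weaker. The map $\beta\mapsto F(\beta,h)$ is convex and differentiable \cite{Tmeasures,Pdiff}. It is also a concave function of $\beta^2$ \cite{AClegendre}, so its derivative is locally Lipschitz. As far as we know, even the existence of a continuous second derivative on $(1,+\infty)$ had not been established for the SK model.

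On the other hand, the Parisi measure of the SK model at a \emph{fixed} temperature is now understood. After the structural results of \cite{ACprop} and the analysis of $\beta$ close to $1$ in \cite{zhou}, Lopatto proved full replica symmetry breaking for every $\beta>1$. We will use the following part of his result.

\begin{theorem}[\cite{lopatto}]\label{t.lopatto}
Let $\xi(r)=r^2/2$. For every $\beta>1$, there exists $q_\beta\in(0,1)$ such that $\supp\pi_{\beta,0}=[0,q_\beta]$.
\end{theorem}

\subsection{Main results}
Our first result determines all the phase transitions of the SK model in zero field.

\begin{theorem}\label{t.sk}
Let $\xi(r)=r^2/2$ and $F(\beta)=F(\beta,0)$.
\begin{enumerate}
\item The function $F$ is real analytic on $(0,1)$ and on $(1,+\infty)$. The functions $\beta\mapsto q_\beta$ and $\beta\mapsto\pi_{\beta,0}(\{q_\beta\})$ are real analytic on $(1,+\infty)$.
\item The function $F$ is of class $C^2$ on $(0,+\infty)$, and
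\begin{equation*}
\lim_{\beta\uparrow1}F'''(\beta)=0,\qquad\lim_{\beta\downarrow1}F'''(\beta)=-1 .
\end{equation*}
\end{enumerate}
\end{theorem}

The first part is a consequence of a statement about all mixed $p$-spin models, for which we need a definition. We call \emph{domain} a relatively open subset of $(0,+\infty)\times\{0\}$ or of $(0,+\infty)^2$, and we write $\theta=(\beta,h)$.

\begin{definition}\label{d.phase}
A compactly supported measure $\mu\in\mcl P(\R_+)$ has \emph{finite shape} if there are points $0=x_0<x_1<\dots<x_n=\max\supp\mu$ with the following properties. The points $x_1,\dots,x_n$ are atoms of $\mu$, and each interval $I_j=(x_{j-1},x_j)$ is either contained in $\supp\mu$ (a \emph{band}) or disjoint from it (a \emph{gap}).

The \emph{shape} records the integer $n$, which intervals are bands, and whether $0\in\supp\mu$. A domain $O$ is a \emph{phase} if the measures $(\pi_\theta)_{\theta\in O}$ have the same finite shape, with points $x_j$ that depend continuously on $\theta$.
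\end{definition}

\begin{theorem}\label{t.main}
For every $\xi$, the free energy is real analytic on every phase, and so are the points $x_1,\dots,x_n$ and their masses. Moreover, a domain $O$ is a phase as soon as one of the following holds.
\begin{enumerate}
\item[(a)] The support of $\pi_\theta$ has the same finite cardinality for all $\theta\in O$.
\item[(b)] For all $\theta\in O$, the support of $\pi_\theta$ is an interval of positive length whose right endpoint is an atom.
\end{enumerate}
\end{theorem}

Theorem~\ref{t.main} does not rely on Theorem~\ref{t.lopatto}. It requires neither strict stability of the atoms nor positivity of the density on the bands. Condition (a) covers every region with a fixed finite number of steps of replica symmetry breaking. Condition (b) is the shape that Parisi's theory assigns to the SK model in a field below the de Almeida--Thouless line. The Parisi measure in a field is studied in \cite{lopattofield}; we do not use that work, and we do not verify (b) here when $h\ne0$.

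The starting point of the proof is an idea of Issa \cite{issa}, which builds on \cite{ACunique,mourrat} and was developed further in \cite{CIM}. After a change of variables, the nonlinear part of the Parisi functional becomes a function $\psi$ on $\mcl P(\R_+)$ that does not depend on $\beta$ or $\xi$. This function is concave along the straight lines $\lambda\mapsto\lambda\mu+(1-\lambda)\nu$. It is therefore the lower envelope of affine functions $\mu\mapsto\int\chi\,\d\mu-\psi_*(\chi)$, where
\begin{equation*}
\psi_*(\chi)=\inf_\mu\left\{\int\chi\,\d\mu-\psi(\mu)\right\}
\end{equation*}
is its Fenchel--Moreau dual; here we take the infimum over compactly supported probability measures. In \cite{issa}, this is used to obtain a Hopf-like formula. We use it instead to study regularity. For an explicit function $\chi_\beta$, we have
\begin{equation}\label{e.dual}
F(\beta,h)=\frac{\beta^2\xi(1)}{2}+\psi_*(\chi_\beta),
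\end{equation}
and one expects the dual of a smooth function to be smooth wherever that function has nondegenerate curvature.

The difficulty is that the atoms of the Parisi measure move with $\beta$. In the terminology of \cite{issa}, the measure then varies in the transport geometry and not along straight lines. Along transport geodesics, $\psi$ is in fact convex when $h=0$ \cite{CIM2}. We show that the duality holds with a quadratic remainder, in a norm for which moving an atom by $\eps$ is a perturbation of size $\eps$. The additional terms created by the motion of the atoms have a favorable sign at a minimizer. It follows that the linearized optimality conditions have a trivial kernel. We then write those conditions as an analytic equation of Fredholm type, and apply the implicit function theorem.

Several ingredients come from earlier work. The quadratic remainder is obtained by making quantitative the stochastic control proof of strict convexity of \cite{ACunique,JT}. The optimality conditions in Proposition~\ref{p.optimal} are well known \cite{Tmeasures,ACprop,JTphase}. Obtaining analyticity for parabolic equations from the implicit function theorem is classical, see for instance \cite{angenent}. Finally, Theorem~\ref{t.main} is similar in spirit to the analytic dependence of regular equilibrium measures in logarithmic potential theory \cite{KM}.

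\subsection{Organization of the paper}
In Section~\ref{s.functional} we define $\psi$ and collect estimates on the Parisi equation. In Section~\ref{s.duality} we prove the quadratic remainder and derive the optimality conditions. Section~\ref{s.analytic} shows that the quantities in those conditions are analytic functions of the measure, in suitable coordinates. Theorem~\ref{t.main} is proved in Section~\ref{s.mixed} and Theorem~\ref{t.sk} in Section~\ref{s.sk}. Section~\ref{s.interpretation} contains comments and conjectures.

\section{The Parisi functional}\label{s.functional}

Let $g_t(y)=(2\pi t)^{-1/2}e^{-y^2/(2t)}$, let $P_t$ be the convolution with $g_t$, and let $P_0$ be the identity. We allow $t$ to range over the sector $\Sigma=\{t\in\C\setminus\{0\}:|\arg t|<\pi/4\}$. The maps $t\mapsto g_t$ and $t\mapsto\partial_yg_t$ are holomorphic from $\Sigma$ to $L^1(\R)$, and
\begin{equation}\label{e.heat}
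\|g_t\|_{L^1}\le C,\qquad\|\partial_yg_t\|_{L^1}\le C|t|^{-1/2}.
\end{equation}
We let $E^k$ be the Banach algebra of functions on $\R$ whose derivatives of order $0,\dots,k$ are bounded and uniformly continuous.

We call \emph{Volterra operator} a linear operator $\mcl V$, acting on bounded functions from a bounded interval to a Banach space, such that
\begin{equation*}
\|\mcl Vw(s)\|\le C\int_{r<s}|s-r|^{-1/2}\|w(r)\|\,\d r,
\end{equation*}
or such that this holds with $r>s$ in place of $r<s$. Iterating the bound gives $\|\mcl V^k\|^{1/k}\to0$, so $\mathrm{Id}-\mcl V$ is invertible. The same iteration gives Gronwall's lemma for the kernel $|s-r|^{-1/2}$.

Fix $T>0$ and a measurable function $\zeta:[0,T]\to[-1,1]$. It will be important that $\zeta$ need not be monotone or nonnegative. We consider the equation
\begin{equation}\label{e.mild}
u(x)=P_{T-x}\tanh+\frac12\int_x^T\zeta(r)\,\partial_yP_{r-x}\big(u(r)^2\big)\,\d r,\qquad x\in[0,T],
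\end{equation}
and write $u_k=\partial_y^ku$. This is the integral form of $\mcl Lu=0$ and $u(T)=\tanh$, where
\begin{equation*}
\mcl L=\partial_x+\tfrac12\partial_y^2+\zeta u\,\partial_y .
\end{equation*}
In this section and the next, constants are uniform in $\zeta$ and locally uniform in $h$. They may depend on $T$.

\begin{lemma}\label{l.pde}
Equation \eqref{e.mild} has a unique solution $u\in C([0,T];E^0)$. For every $k$, this solution belongs to $C([0,T];E^k)$ with norm at most $C_k$. It is odd in $y$, and it satisfies $|u|<1$ and $u_1(x,y)\ge ce^{-2|y|}$. If $\tilde u$ is the solution associated with $\tilde\zeta$, then
\begin{equation*}
\sup_x\|u(x)-\tilde u(x)\|_{E^k}\le C_k\|\zeta-\tilde\zeta\|_{L^1}.
\end{equation*}
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{e.heat} and Gronwall's lemma, and it implies that $u$ is odd. Fix $k\ge4$. The contraction principle gives a solution with values in $E^k$ on an interval ending at $T$, and this solution can be continued as long as its norm stays bounded. It satisfies $\mcl Lu=0$ for almost every $x$. By It\^o's formula, $u(x,y)=\E\tanh X_T$, where $X$ is the diffusion with drift $\zeta u$ and unit variance started from $y$ at time $x$. Hence $|u|\le1$. For $1\le i\le k$, the function $\partial_y^i(u^2)$ is the sum of $2uu_i$ and of products of lower derivatives. Gronwall's lemma and induction on $i$ bound $u_i$, so the solution is global.

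Differentiating the equation gives $\mcl Lu_1=-\zeta u_1^2$. By the Feynman--Kac formula and Jensen's inequality,
\begin{equation*}
u_1(x,y)=\E\Big[\sech^2(X_T)\,e^{\int_x^T\zeta(r)u_1(r,X_r)\d r}\Big]\ge c\,\E e^{-2|X_T|}\ge c'e^{-2|y|}.
\end{equation*}
In particular $u$ is strictly increasing in $y$, so $|u|<1$. Finally,
\begin{equation*}
u(x)-\tilde u(x)=\frac12\int_x^T(\zeta-\tilde\zeta)P_{r-x}\partial_y(u^2)\,\d r+\frac12\int_x^T\tilde\zeta\,\partial_yP_{r-x}(u^2-\tilde u^2)\,\d r,
\end{equation*}
and Gronwall's lemma gives the last estimate.
\end{proof}

From now on, $W$ is a standard Brownian motion and $X$ is the solution of
\begin{equation*}
\d X_x=\zeta(x)u(x,X_x)\,\d x+\d W_x,\qquad X_0=h.
\end{equation*}
Given a polynomial $Q$ in $u,u_1,u_2,u_3$, we write $\langle Q\rangle(x)$ for the expectation of $Q$ evaluated at $(x,X_x)$. This is a continuous function of $x$. We set
\begin{equation*}
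\Gamma=\langle u^2\rangle,\qquad A=\langle u_2^2\rangle,\qquad B=\langle u_1^3\rangle .
\end{equation*}

\begin{lemma}\label{l.moments}
For every $Q$, the map $(\zeta,h)\mapsto\langle Q\rangle$ is Lipschitz from $L^1\times\R$ to $C([0,T])$. We have $\Gamma'=\langle u_1^2\rangle\ge c$ and $B\ge c$. The functions $\Gamma'$, $A$ and $B$ are Lipschitz, and almost everywhere
\begin{equation}\label{e.ito}
\Gamma''=A-2\zeta B,\qquad A'=\langle u_3^2\rangle-6\zeta\langle u_1u_2^2\rangle,\qquad B'=3\langle u_1u_2^2\rangle-3\zeta\langle u_1^4\rangle .
\end{equation}
\end{lemma}

\begin{proof}
If $X$ and $\tilde X$ are driven by the same Brownian motion, Lemma~\ref{l.pde} and Gronwall's lemma give $\sup_x|X_x-\tilde X_x|\le C(\|\zeta-\tilde\zeta\|_{L^1}+|h-\tilde h|)$. This proves the first claim. The identities follow from It\^o's formula together with
\begin{equation*}
\mcl Lu=0,\qquad\mcl Lu_1=-\zeta u_1^2,\qquad\mcl Lu_2=-3\zeta u_1u_2 .
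\end{equation*}
The lower bounds follow from $u_1\ge ce^{-2|y|}$ and $\E|X_x|\le C$.
\end{proof}

We define
\begin{equation*}
\Phi_\zeta(x)=P_{T-x}\log\cosh+\frac12\int_x^T\zeta(r)P_{r-x}\big(u(r)^2\big)\,\d r .
\end{equation*}
Then $\partial_y\Phi_\zeta=u$ and $\partial_x\Phi_\zeta+\frac12(u_1+\zeta u^2)=0$. For $\mu\in\mcl P([0,T])$, we take $\zeta(x)=\mu([0,x])$ and set
\begin{equation*}
\psi(\mu)=\frac T2-\Phi_\zeta(0,h),\qquad\chi^\mu(x)=\frac12\int_0^x\Gamma(r)\,\d r .
\end{equation*}
If $\zeta=1$ on $[b,T]$, then $u(x)=\tanh$ and $\Phi_\zeta(x)=\log\cosh+(T-x)/2$ for $x\in[b,T]$. Hence $\psi(\mu)$ and $\chi^\mu$ do not depend on the choice of $T\ge\max\supp\mu$. Up to a dilation of $\R_+$ and an additive constant, $\psi$ is the functional of \cite{issa} for Ising spins.

Let $\gamma_\beta:\R_+\to\R_+$ be the inverse of $\beta^2\xi'$, and let
\begin{equation*}
\chi_\beta(x)=\frac12\int_0^x\gamma_\beta(r)\,\d r=\frac12\sup_{q\ge0}\big\{xq-\beta^2\xi(q)\big\}.
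\end{equation*}
We have $\gamma_\beta(x)=\gamma_1(x/\beta^2)$. The function $\gamma_1$ is concave and real analytic on $(0,+\infty)$, and it is also analytic at $0$ if $\xi''(0)>0$. We set $T_\beta=\beta^2\xi'(1)$, so that $\chi_\beta(T_\beta)=(T_\beta-\beta^2\xi(1))/2$. The change of variables $x=\beta^2\xi'(q)$ and an integration by parts turn \eqref{e.parisi} into
\begin{equation}\label{e.parisi2}
F(\theta)=\frac{\beta^2\xi(1)}2+\min_{\mu\in\mcl P([0,T_\beta])}J_\theta(\mu),\qquad J_\theta(\mu)=\int\chi_\beta\,\d\mu-\psi(\mu).
\end{equation}
The minimizer $\mu_\theta$ is the image of $\pi_\theta$ under $\beta^2\xi'$. Definition~\ref{d.phase} and Theorem~\ref{t.main} are unaffected if $\pi_\theta$ is replaced by $\mu_\theta$, and we work with $\mu_\theta$ below.

\section{Fenchel--Moreau duality with a quadratic remainder}\label{s.duality}

For $\delta\in L^1([0,T])$, we define
\begin{equation*}
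\|\delta\|_*^2=\int_0^T\Big(\int_x^T\delta(r)\,\d r\Big)^2\d x .
\end{equation*}
For probability measures, $\|\nu-\mu\|_*$ denotes the norm of the difference of their distribution functions.

\begin{proposition}\label{p.strong}
There exists $c>0$ such that for all measurable $\zeta,\tilde\zeta:[0,T]\to[0,1]$,
\begin{equation}\label{e.strong}
\Phi_{\tilde\zeta}(0,h)\ge\Phi_\zeta(0,h)+\frac12\int_0^T(\tilde\zeta-\zeta)\Gamma_\zeta+c\|\tilde\zeta-\zeta\|_*^2 .
\end{equation}
Consequently,
\begin{equation}\label{e.monotone}
\int_0^T(\Gamma_{\tilde\zeta}-\Gamma_\zeta)(\tilde\zeta-\zeta)\ge4c\|\tilde\zeta-\zeta\|_*^2,
\end{equation}
and for all $\mu,\nu\in\mcl P([0,T])$,
\begin{equation}\label{e.tangent}
\psi(\nu)\le\psi(\mu)+\int\chi^\mu\,\d(\nu-\mu)-c\|\nu-\mu\|_*^2 .
\end{equation}
\end{proposition}

Since $T$ is arbitrary, \eqref{e.tangent} shows that $\psi_*(\chi^\mu)=\int\chi^\mu\,\d\mu-\psi(\mu)$. Thus $\chi^\mu$ is an optimizer in the dual representation of $\psi(\mu)$, and the corresponding affine function separates from $\psi$ quadratically.

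\begin{proof}
Let $u$ and $X$ be associated with $\zeta$, and let $\alpha_x=u(x,X_x)$. This is a martingale bounded by $1$, with $\d\alpha_x=u_1(x,X_x)\,\d W_x$ and $\alpha_T=\tanh X_T$. We set $\delta=\tilde\zeta-\zeta$ and $Z=\int_0^T\delta(x)\alpha_x\,\d x$.

\smallskip
\noindent Step 1. We show that
\begin{equation*}
\Phi_{\tilde\zeta}(0,h)\ge\Phi_\zeta(0,h)+\frac12\int_0^T\delta\,\Gamma_\zeta+\frac{e^{-2T}}2\E\big[Z^2\sech^2X_T\big].
\end{equation*}
Let $Y_x=h+W_x+\int_0^x\tilde\zeta(r)\alpha_r\,\d r$, so that $Y_T=X_T+Z$. The drift of $\Phi_{\tilde\zeta}(x,Y_x)$ is $\tilde\zeta(\tilde u\alpha-\tilde u^2/2)$, which is at most $\tilde\zeta\alpha^2/2$. Therefore
\begin{equation*}
\Phi_{\tilde\zeta}(0,h)\ge\E\log\cosh(X_T+Z)-\frac12\int_0^T\tilde\zeta\,\Gamma_\zeta,
\end{equation*}
with equality when $\tilde\zeta=\zeta$. Since $|Z|\le T$ and $\cosh(y+z)\le e^{|z|}\cosh y$, Taylor's formula gives
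\begin{equation*}
\log\cosh(X_T+Z)\ge\log\cosh X_T+\alpha_TZ+\frac{e^{-2T}}2Z^2\sech^2X_T .
\end{equation*}
The martingale property gives $\E[\alpha_TZ]=\int_0^T\delta\,\Gamma_\zeta$, and the claim follows.

\smallskip
\noindent Step 2. We show that $\E[Z^2\sech^2X_T]\ge c\|\delta\|_*^2$.

Let $D(x)=\int_x^T\delta$. Integrating by parts, $Z=D(0)\alpha_0+\int_0^TD\,\d\alpha$. By Lemma~\ref{l.moments},
\begin{equation*}
\E Z^2=D(0)^2\alpha_0^2+\int_0^TD^2\,\Gamma_\zeta'\ge c\big(D(0)^2\alpha_0^2+\|\delta\|_*^2\big).
\end{equation*}
Since $u_1$ is bounded, the Burkholder--Davis--Gundy inequality and the previous display give $\E Z^4\le C(\E Z^2)^2$. We also have $\E\cosh^4X_T\le C$. By H\"older's inequality,
\begin{equation*}
\E Z^2\le\E\big[Z^2\sech^2X_T\big]^{1/2}\,\E[Z^4]^{1/4}\,\E[\cosh^4X_T]^{1/4}.
\end{equation*}
Hence $\E Z^2\le C\,\E[Z^2\sech^2X_T]$, which proves the claim.

\smallskip
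\noindent Step 3. Conclusion.

The first two steps give \eqref{e.strong}. Adding it to the same inequality with $\zeta$ and $\tilde\zeta$ exchanged gives \eqref{e.monotone}. When $\zeta$ and $\tilde\zeta$ are the distribution functions of $\mu$ and $\nu$, we have $\frac12\int\delta\,\Gamma_\zeta=-\int\chi^\mu\,\d(\nu-\mu)$, and we obtain \eqref{e.tangent}.
\end{proof}

Given $\theta$ and $\zeta$, we define
\begin{equation*}
G=\Gamma-\gamma_\beta,\qquad R=\frac{A-\gamma_\beta''}{2B}.
\end{equation*}
The function $R$ is locally Lipschitz on $(0,T]$, and on $[0,T]$ if $\xi''(0)>0$. By \eqref{e.ito}, almost everywhere,
\begin{equation}\label{e.G2}
G''=2B\,(R-\zeta).
\end{equation}

\begin{proposition}\label{p.optimal}
Let $T>T_\beta$, and let $\zeta$, $G$ and $R$ be associated with $\mu_\theta$.
\begin{enumerate}
\item For every $\nu\in\mcl P([0,T])$, we have $J_\theta(\nu)\ge J_\theta(\mu_\theta)+c\|\nu-\mu_\theta\|_*^2$. In particular, \eqref{e.dual} holds.
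\item If $x,x'\in\supp\mu_\theta$, then $G(x)=0$ and $\int_x^{x'}G=0$. If in addition $x>0$, then $G'(x)\le0$. If $0\in\supp\mu_\theta$, then $h=0$.
\item If $[a,b]\subseteq\supp\mu_\theta$ with $a<b$, then $\gamma_\beta$ is analytic near $[a,b]$, and $\zeta=R$ on $[a,b)$.
\item The map $\theta\mapsto\mu_\theta$ is weakly continuous. The function $F$ is of class $C^1$, with
\begin{equation}\label{e.gradient}
\partial_\beta F=\beta\Big(\xi(1)-\int\xi(\gamma_\beta)\,\d\mu_\theta\Big),\qquad\partial_hF=u(0,h).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\mu=\mu_\theta$. Let $\nu\in\mcl P([0,T_\beta])$ and $\mu_\lambda=\mu+\lambda(\nu-\mu)$ for $\lambda\in(0,1]$. By \eqref{e.tangent} and the minimality of $\mu$,
\begin{equation*}
\lambda\int\chi^{\mu_\lambda}\,\d(\nu-\mu)\le\psi(\mu_\lambda)-\psi(\mu)\le\lambda\int\chi_\beta\,\d(\nu-\mu).
\end{equation*}
We divide by $\lambda$ and let $\lambda\to0$, using Lemma~\ref{l.moments}. We find that $V=\chi^\mu-\chi_\beta$ reaches its maximum over $[0,T_\beta]$ at every point of $\supp\mu$. We have $V'=G/2$, which is negative on $[T_\beta,T]$ because $\Gamma<1\le\gamma_\beta$ there. So the points of $\supp\mu$ maximize $V$ over $[0,T]$. Together with \eqref{e.tangent}, this proves (1).

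It also proves (2), except for the claims at the origin. If $0$ maximizes $V$, then $u(0,h)^2=G(0)\le0$. Hence $G(0)=0$, and $h=0$ because $u(0,\cdot)$ is odd and strictly increasing.

In (3), we have $\gamma_\beta=\Gamma$ on $[a,b]$. If $a=0$, this shows that $\gamma_\beta$ is Lipschitz near $0$, which forces $\xi''(0)>0$. So $\gamma_\beta$ is analytic near $[a,b]$ in all cases. By \eqref{e.G2}, $\zeta=R$ almost everywhere on $[a,b]$, and we conclude by right continuity.

Finally, $J_\theta(\nu)$ and its gradient in $\theta$ are jointly continuous in $(\theta,\nu)$, the set $\mcl P([0,T])$ is compact, and the minimizer is unique by (1). So the minimizer is continuous in $\theta$, and the envelope theorem applies. Since $\partial_\beta\chi_\beta=-\beta\,\xi(\gamma_\beta)$, we obtain (4).
\end{proof}

\section{Analytic dependence in the Parisi equation}\label{s.analytic}

A distribution function is not a differentiable function of the position of one of its jumps, even in $L^1$. We therefore rescale each interval between jumps to $[0,1]$. Fix $n\ge1$. Let $\mcl U$ be the open subset of $\R^n\times C([0,1])^n$ made of the points
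\begin{equation*}
\omega=(x_1,\dots,x_n,z_1,\dots,z_n)
\end{equation*}
such that $0<x_1<\dots<x_n<T$ and $\|z_j\|_\infty<1$ for every $j$. We set $x_0=0$ and $\ell_j=x_j-x_{j-1}$, and we define $\zeta_\omega$ by
\begin{equation*}
\zeta_\omega(x_{j-1}+s\ell_j)=z_j(s)\quad\text{for }s\in[0,1),\qquad\zeta_\omega=1\quad\text{on }[x_n,T].
\end{equation*}
For a function $f$ on $[0,T]$, we write $f^{[j]}(s)=f(x_{j-1}+s\ell_j)$ for $s\in[0,1]$. We refer to \cite[Chapter~4]{BT} for analytic maps between Banach spaces and for the analytic implicit function theorem.

\begin{proposition}\label{p.analytic}
Take $\zeta=\zeta_\omega$. For every polynomial $Q$ and every $j$, the map $(h,\omega)\mapsto\langle Q\rangle^{[j]}$ is real analytic from $\R\times\mcl U$ to $C([0,1])$. The maps $(h,\omega)\mapsto A^{[j]}$ and $(h,\omega)\mapsto B^{[j]}$ are real analytic with values in $C^1([0,1])$.
\end{proposition}

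\begin{proof}
We build holomorphic extensions near a given real point, so all spaces in this proof are complex. By Cauchy's estimates, a locally bounded map with values in a space of bounded continuous functions of $s$ is holomorphic as soon as its value at each $s$ is holomorphic.

\smallskip
\noindent Step 1. We show that $v_j(s)=u(x_{j-1}+s\ell_j,h+\cdot)$ is an analytic function of $(h,\omega)$ with values in $C([0,1];E^4)$.

Consider the equation
\begin{equation}\label{e.backward}
v(s)=P_{\ell(1-s)}f+\frac\ell2\int_s^1z(r)\,\partial_yP_{\ell(r-s)}\big(v(r)^2\big)\,\d r .
\end{equation}
It has at most one solution, by Gronwall's lemma. The function $v_j$ solves it with $\ell=\ell_j$, $z=z_j$, and with $f=v_{j+1}(0)$ if $j<n$ and $f=\tanh(h+\cdot)$ if $j=n$. By \eqref{e.heat}, the right-hand side is a holomorphic function of
\begin{equation*}
(\ell,z,f,v)\in\Sigma\times C([0,1])\times E^4\times C([0,1];E^4)
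\end{equation*}
with values in $C([0,1];E^4)$. Its derivative in $v$ is a Volterra operator. By the implicit function theorem, any solution extends to a holomorphic family of solutions indexed by the nearby $(\ell,z,f)$. The map $h\mapsto\tanh(h+\cdot)\in E^4$ is holomorphic for $|\operatorname{Im}h|<\pi/2$. We conclude by downward induction on $j$.

\smallskip
\noindent Step 2. We show that the density $\rho_j(s)$ of $X_{x_{j-1}+s\ell_j}-h$ is an analytic function of $(h,\omega)$ with values in the space $C_b((0,1];L^1(\R))$ of bounded continuous functions.

Applying It\^o's formula to solutions of the backward heat equation, we see that the law of this random variable solves
\begin{equation}\label{e.forward}
\rho(s)=P_{\ell s}\kappa-\ell\int_0^sz(r)\,\partial_yP_{\ell(s-r)}\big(v(r)\rho(r)\big)\,\d r .
\end{equation}
Here $(\ell,z,v)=(\ell_j,z_j,v_j)$, while $\kappa$ is the Dirac mass at $0$ if $j=1$, and $\kappa=\rho_{j-1}(1)$ if $j>1$. The right-hand side belongs to $C_b((0,1];L^1(\R))$, so the law has a density in this space. Equation \eqref{e.forward} reads $(\mathrm{Id}-\mcl V)\rho=(P_{\ell s}\kappa)_s$, where $\mcl V$ is a Volterra operator that depends holomorphically on $(\ell,z,v)$. We invert $\mathrm{Id}-\mcl V$ and conclude by upward induction on $j$.

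\smallskip
\noindent Step 3. Conclusion.

Let $Q(s)\in E^0$ be the polynomial $Q$ evaluated at $v_j(s)$ and its derivatives. Then $\langle Q\rangle^{[j]}(s)=\int Q(s)\rho_j(s)\,\d y$, which is holomorphic with values in $C_b((0,1])$. As $s\to0$, the integral in \eqref{e.forward} tends to $0$ in $L^1$, and $P_{\ell_js}Q(s)\to Q(0)$ uniformly. So this function has a limit at $0$, and it takes its values in the closed subspace $C([0,1])$.

By \eqref{e.ito}, the derivative of $A^{[j]}$ is $\ell_j(\langle u_3^2\rangle^{[j]}-6z_j\langle u_1u_2^2\rangle^{[j]})$, which is analytic with values in $C([0,1])$. The same argument applies to $B^{[j]}$.
\end{proof}

\section{Mixed models}\label{s.mixed}

In this section we prove Theorem~\ref{t.main}. Let $O$ be a phase and $\theta_0=(\beta_0,h_0)\in O$. We fix $T>T_{\beta_0}$ and work with $\theta\in O$ close to $\theta_0$. If $n=0$, then $\mu_\theta$ is the Dirac mass at $0$, so $h=0$ and $F=\beta^2\xi(1)/2$ on $O$. We therefore assume that $n\ge1$.

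\subsection{The equations of a phase}
We call a gap \emph{free} if both of its endpoints are in the support. The only gap that can fail to be free is $I_1$, and in that case $\zeta=0$ on $I_1$. Let $\Omega$ be the closed subspace of $\R^n\times C([0,1])^n$ in which $z_j$ is constant for each free gap, and $z_1=0$ if $I_1$ is a gap that is not free.

For $\omega\in\Omega\cap\mcl U$, let $G$ and $R$ be associated with $\theta$ and $\zeta_\omega$. We define $\mcl E(\theta,\omega)\in\Omega$ by its components
\begin{equation}\label{e.system}
\begin{cases}
G(x_j)&\text{for }j=1,\dots,n,\\[2pt]
\int_{x_{j-1}}^{x_j}G&\text{for each free gap }I_j,\\[2pt]
z_j-R^{[j]}&\text{for each band }I_j .
\end{cases}
\end{equation}

By Proposition~\ref{p.optimal}, the distribution function of $\mu_\theta$ is $\zeta_{\omega(\theta)}$ for some $\omega(\theta)\in\Omega$ whose components $z_j$ are Lipschitz, and
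\begin{equation*}
\mcl E(\theta,\omega(\theta))=0 .
\end{equation*}
Since $x_n$ is an atom, we have $0\le z_j<1$, so $\omega(\theta)\in\mcl U$. We write $\omega_0=\omega(\theta_0)$.

\begin{lemma}\label{l.fredholm}
The map $\theta\mapsto\omega(\theta)$ is continuous. The map $\mcl E$ is real analytic near $(\theta_0,\omega_0)$, and $L=\partial_\omega\mcl E(\theta_0,\omega_0)$ is the sum of the identity of $\Omega$ and a compact operator.
\end{lemma}

\begin{proof}
The points $x_j$ are continuous by assumption. By Proposition~\ref{p.optimal}(4), the distribution function of $\mu_\theta$ is continuous in $\theta$ for the $L^1$ norm. This gives the continuity of its values on the gaps. On a band we have $z_j=R^{[j]}$, which is continuous in $\theta$ for the uniform norm by Lemma~\ref{l.moments}.

By Proposition~\ref{p.optimal}(3), the function $\gamma_{\beta_0}$ extends holomorphically to a neighborhood of the closure of each band. So $(\gamma_\beta'')^{[j]}$ is an analytic function of $(\beta,x_{j-1},x_j)$ with values in $C^1([0,1])$. The numbers $\gamma_\beta(x_j)$ and $\chi_\beta(x_j)$ are analytic as well, since $x_j>0$ for $j\ge1$. By Proposition~\ref{p.analytic} and the bound $B\ge c$, the map $\mcl E$ is analytic, and on each band $R^{[j]}$ is analytic with values in $C^1([0,1])$. This space embeds compactly in $C([0,1])$, and the remaining components of $\mcl E$ are finite-dimensional. Hence $L-\mathrm{Id}$ is compact.
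\end{proof}

\subsection{Nondegeneracy}
The next proposition is the main step of the proof.

\begin{proposition}\label{p.injective}
The operator $L$ is injective.
\end{proposition}

\begin{proof}
Write $\omega_0=(x_j,z_j)_j$, and let $\dot\omega=(\dot x_j,\dot z_j)_j\in\Omega$ satisfy $L\dot\omega=0$. For small $\eps\ge0$, we set $\omega_\eps=\omega_0+\eps\dot\omega$, so that
\begin{equation}\label{e.small}
\mcl E(\theta_0,\omega_\eps)=O(\eps^2).
\end{equation}
We use the index $\eps$ for the objects associated with $(\theta_0,\omega_\eps)$; in particular $x_j^\eps=x_j+\eps\dot x_j$, $x_0^\eps=0$ and $I_j^\eps=(x_{j-1}^\eps,x_j^\eps)$. We set
\begin{equation*}
\delta_\eps=\zeta_\eps-\zeta_0,\qquad K_\eps=\Gamma_\eps-\Gamma_0=G_\eps-G_0,\qquad m_j=\mu_{\theta_0}(\{x_j\})>0 .
\end{equation*}
Let $S_j$ be the interval with endpoints $x_j$ and $x_j^\eps$. Up to finitely many points, $\delta_\eps$ vanishes outside the disjoint sets $S_j$ and $I_j\cap I_j^\eps$. Since the functions $z_j$ are Lipschitz,
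\begin{equation}\label{e.delta}
\delta_\eps=O(\eps)\ \text{ on }I_j\cap I_j^\eps,\qquad\delta_\eps=-\operatorname{sign}(\dot x_j)\,m_j+O(\eps)\ \text{ on }S_j .
\end{equation}
Thus $\|\delta_\eps\|_{L^1}=O(\eps)$. By Lemma~\ref{l.moments}, applied to $u^2$ and $u_1^2$,
\begin{equation}\label{e.K}
\|K_\eps\|_\infty+\|K_\eps'\|_\infty=O(\eps).
\end{equation}

\smallskip
\noindent Step 1. We show that
\begin{equation}\label{e.identity}
\int_0^TK_\eps\delta_\eps=\eps^2\sum_{j=1}^nm_j\,\dot x_j^2\,G_0'(x_j)+O(\eps^3).
\end{equation}

Let $I_j$ be a band. By \eqref{e.G2} and \eqref{e.small}, $G_\eps''=O(\eps^2)$ on $I_j^\eps$. We also have $G_\eps=O(\eps^2)$ at both endpoints of $I_j^\eps$. At a positive endpoint this is part of \eqref{e.small}. If the endpoint is $0$, then $h_0=0$ by Proposition~\ref{p.optimal}(2), and $G_\eps(0)=0$ because $u$ is odd. Hence $G_\eps=O(\eps^2)$ on $I_j^\eps$. Since $G_0=0$ on $I_j$, the set $I_j\cap I_j^\eps$ contributes $O(\eps^3)$ to the integral.

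Let $I_j$ be a free gap. On $I_j\cap I_j^\eps$, the function $\delta_\eps$ is the constant $\eps\dot z_j$. We have $\int_{I_j}G_0=0$ and $\int_{I_j^\eps}G_\eps=O(\eps^2)$. Moreover, $G_0$ and $G_\eps$ are $O(\eps)$ on each $S_i$, and $|S_i|=O(\eps)$. So $\int_{I_j\cap I_j^\eps}K_\eps=O(\eps^2)$, and the contribution is again $O(\eps^3)$. A gap that is not free contributes $0$.

It remains to consider $S_j$. By \eqref{e.delta} and \eqref{e.K},
\begin{equation*}
\int_{S_j}K_\eps\delta_\eps=-\eps\,m_j\dot x_j\,K_\eps(x_j^\eps)+O(\eps^3).
\end{equation*}
We have $G_\eps(x_j^\eps)=O(\eps^2)$ and $G_0(x_j)=0$, and $G_0'$ is Lipschitz near $x_j$. Therefore $K_\eps(x_j^\eps)=-\eps\dot x_jG_0'(x_j)+O(\eps^2)$. This proves \eqref{e.identity}.

\smallskip
\noindent Step 2. We show that $\|\delta_\eps\|_*=o(\eps)$.

We would like to apply \eqref{e.monotone}, but $\zeta_\eps$ may take negative values. Let $\zeta_\eps^+=\max(\zeta_\eps,0)$. On the free gaps, and on $I_j$ for $j\ge2$, the function $z_j$ is bounded below by a positive constant. So for small $\eps$, negative values can only occur if $I_1$ is a band, and only on $I_1^\eps$. In that case $z_1>0$ on $(0,1]$, and
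\begin{equation*}
\|\zeta_\eps^+-\zeta_\eps\|_{L^1}\le C\eps\,\big|\{s:z_1(s)\le C\eps\}\big|=o(\eps).
\end{equation*}
By Lemma~\ref{l.moments}, replacing $\zeta_\eps$ by $\zeta_\eps^+$ changes $\Gamma_\eps$ by $o(\eps)$, uniformly. It follows from \eqref{e.monotone} that
\begin{equation*}
4c\|\zeta_\eps^+-\zeta_0\|_*^2\le\int_0^TK_\eps\delta_\eps+o(\eps^2).
\end{equation*}
By Proposition~\ref{p.optimal}(2), we have $G_0'(x_j)\le0$ for every $j$. So by \eqref{e.identity} the right-hand side is at most $o(\eps^2)$. Since $\|\cdot\|_*\le\sqrt T\|\cdot\|_{L^1}$, the claim follows.

\smallskip
\noindent Step 3. Conclusion.

For every $\varphi\in C_c^\infty((0,T))$, an integration by parts and Step 2 give
\begin{equation*}
\Big|\int_0^T\varphi\,\delta_\eps\Big|\le\|\varphi'\|_{L^2}\|\delta_\eps\|_*=o(\eps).
\end{equation*}
Choose $\varphi$ with values in $[0,1]$, equal to $1$ near $x_j$, and supported in an interval of small length $\eta$. By \eqref{e.delta},
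\begin{equation*}
\limsup_{\eps\to0}\Big|\frac1\eps\int_0^T\varphi\,\delta_\eps+m_j\dot x_j\Big|\le C\eta .
\end{equation*}
Letting $\eta\to0$ and using $m_j>0$, we find that $\dot x_j=0$ for every $j$. Then $\delta_\eps^{[j]}=\eps\dot z_j$ on $[0,1)$, and Step 2 forces $\dot z_j=0$.
\end{proof}

\subsection{Proof of analyticity}

\begin{proof}[Proof of Theorem~\ref{t.main}]
\noindent Step 1. We show that $F$ is analytic on a phase.

By Lemma~\ref{l.fredholm}, Proposition~\ref{p.injective} and the Fredholm alternative, $L$ is invertible. By the implicit function theorem, the zeros of $\mcl E$ near $(\theta_0,\omega_0)$ form the graph of a real analytic function of $\theta$. Since $\omega(\theta)$ is a continuous family of zeros, it coincides with this function near $\theta_0$. In particular, the points $x_j$ and their masses $z_{j+1}(0)-z_j(1)$ are analytic, with the convention $z_{n+1}=1$.

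It remains to see that the derivatives in \eqref{e.gradient} are analytic. For $u(0,h)=\langle u\rangle^{[1]}(0)$, this follows from Proposition~\ref{p.analytic}. For the other one, let $f=\xi\circ\gamma_\beta$ and write
\begin{equation*}
\int f\,\d\mu_\theta=f(x_n)-\sum_{j=1}^n\int_{I_j}f'\zeta_{\omega(\theta)} .
\end{equation*}
The $j$-th integral equals $z_j\,(f(x_j)-f(x_{j-1}))$ for a gap, and $\ell_j\int_0^1(f')^{[j]}z_j$ for a band. Both expressions are analytic in $\theta$.

\smallskip
\noindent Step 2. We show that (a) implies that $O$ is a phase.

The origin is not in the support when $h>0$, by Proposition~\ref{p.optimal}(2). It is in the support when $h=0$, by \cite[Theorem~1]{ACprop}. So the shape is constant on $O$. If measures with $k$ atoms converge weakly to a measure with $k$ atoms, then their ordered atoms converge. The continuity of the points $x_j$ thus follows from Proposition~\ref{p.optimal}(4).

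\smallskip
\noindent Step 3. We show that (b) implies that $O$ is a phase.

Write $\supp\mu_\theta=[a,b]$. If $h=0$, then $a=0$ as in Step 2, and the shape consists of one band. If $h>0$, then $a>0$, and $\mu_\theta(\{a\})=R(a)$ by Proposition~\ref{p.optimal}(3). The variable $X_a$ is then a nondegenerate Gaussian, and $u(a,\cdot)$ is not affine, so $A(a)>0$. Since $\gamma_\beta''\le0$, the point $a$ is an atom. The shape thus consists of a gap followed by a band.

Let $\theta_k\to\theta$ in $O$, and assume that the endpoints of $\supp\mu_{\theta_k}$ converge to $a'$ and $b'$. Weak convergence gives $[a,b]\subseteq[a',b']$. The functions $G$ associated with $\theta_k$ converge uniformly to the one associated with $\theta$, which therefore vanishes on $[a',b']$. By \eqref{e.G2}, the distribution function of $\mu_\theta$ agrees almost everywhere on $(a',b')$ with the continuous function $R$. So $\mu_\theta$ has no atom in $(a',b')$. Since $b$ is an atom, and $a$ is an atom or is $0$, we obtain $(a',b')=(a,b)$. The endpoints are therefore continuous.
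\end{proof}

\section{The Sherrington--Kirkpatrick model}\label{s.sk}

In this section $\xi(r)=r^2/2$ and $h=0$, and we write $\mu_\beta=\mu_{(\beta,0)}$. We have $\gamma_\beta(x)=x/\beta^2$ and $R=A/(2B)$. By Theorem~\ref{t.lopatto}, for $\beta>1$ the support of $\mu_\beta$ is $[0,b_\beta]$, where $b_\beta=\beta^2q_\beta$.

\subsection{The low-temperature phase}
The existence of an atom at the top of the support is also part of the description in \cite{lopatto}. We include a short proof, for which we claim no novelty, because we will use the explicit bound.

\begin{lemma}\label{l.atom}
For every $\beta>1$, we have $\mu_\beta(\{b_\beta\})\ge1/3$.
\end{lemma}

\begin{proof}
\noindent Step 1. We show that for every $b>0$ and $\mu\in\mcl P([0,b])$,
\begin{equation}\label{e.sech}
\E\sech^6X_b\ge\tfrac34\,\E\sech^4X_b .
\end{equation}
We take $T=b$, so that $u_1(b)=\sech^2$. By Lemma~\ref{l.moments}, we may assume that $\mu$ has finite support. Write the law of $X_x$ as $e^{\zeta(x)\Phi_\zeta(x,y)}r_x(\d y)$. On an interval where $\zeta$ equals a constant $m$, the function $e^{m\Phi_\zeta}$ solves the backward heat equation, and $X$ is the corresponding Doob transform of Brownian motion. So $r_x$ evolves there by the heat equation. At an atom $x$ of $\mu$, the measure $r_x$ is multiplied by $e^{-\mu(\{x\})\Phi_\zeta(x,\cdot)}$.

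This factor is even and nonincreasing on $\R_+$, because $\Phi_\zeta$ is even and convex in $y$. The class of nonnegative functions with these two properties is stable under products and under convolution with $g_t$. Since $r_0$ is a multiple of the Dirac mass at $0$ and $\zeta(b)=1$, the density of $X_b$ is $r(y)\cosh y$ for some $r$ in this class.

Both $r$ and $\sech^2$ are nonincreasing functions of $|y|$. Chebyshev's association inequality for the measure $\sech^3(y)\,\d y$ gives
\begin{equation*}
\frac{\E\sech^6X_b}{\E\sech^4X_b}=\frac{\int r\sech^5}{\int r\sech^3}\ge\frac{\int\sech^5}{\int\sech^3}=\frac34 .
\end{equation*}

\smallskip
\noindent Step 2. Conclusion.

At $b=b_\beta$ we have $u=\tanh$, so $u_1^3=\sech^6$ and $u_2^2=4(\sech^4-\sech^6)$. By Proposition~\ref{p.optimal}(3) and \eqref{e.sech},
\begin{equation*}
\mu_\beta([0,b))=\frac{A(b)}{2B(b)}=2\left(\frac{\E\sech^4X_b}{\E\sech^6X_b}-1\right)\le\frac23 .\qedhere
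\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sk}(1)]
On $(0,1)$, we have $F(\beta)=\beta^2/4$. By Theorem~\ref{t.lopatto} and Lemma~\ref{l.atom}, the domain $(1,+\infty)\times\{0\}$ satisfies condition (b) of Theorem~\ref{t.main}.
\end{proof}

\subsection{The critical point}
As $\beta\downarrow1$, the band shrinks to a point and Theorem~\ref{t.main} gives no uniform information. Instead we solve the equation of the band for complex values of its length. For $b_0>0$, we write $\Sigma_0=\{b\in\Sigma:|b|<b_0\}$.

\begin{proof}[Proof of Theorem~\ref{t.sk}(2)]
We use the notation of Section~\ref{s.analytic} with $n=1$, $x_1=b$ and $z_1=z$.

\smallskip
\noindent Step 1. We show that if $b_0$ is small enough, then $R^{[1]}$ extends to a holomorphic map $\mcl R(b,z)\in C([0,1])$, defined for $b\in\Sigma_0$ and complex $z$ with $\|z\|_\infty<1$, such that $\|\mcl R(b,z)\|_\infty\le C|b|$.

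Take $\ell=b$ and $f=\tanh$ in \eqref{e.backward}. By \eqref{e.heat}, the quadratic term comes from a bilinear map of norm at most $C|b|^{1/2}$. So for small $b_0$, the contraction principle gives a solution $v$ that is holomorphic in $(b,z)$ and uniformly bounded in $C([0,1];E^4)$. For every $f\in E^{k+2}$ and $t\in\Sigma$, we have $\|P_tf-f\|_{E^k}\le C|t|\,\|f\|_{E^{k+2}}$. Letting the derivative in \eqref{e.backward} act on $v^2$, we deduce that
\begin{equation*}
\sup_s\|v(s)-\tanh\|_{E^3}\le C|b| .
\end{equation*}
The operator $\mcl V$ in \eqref{e.forward} has norm at most $C|b|^{1/2}$. Since $|v(r,y)|\le|y|+C|b|$, we also have $\|v(r)g_{br}\|_{L^1}\le C|b|^{1/2}$. So $\mcl V$ sends $(g_{bs})_s$ to a function of norm at most $C|b|$, and therefore
\begin{equation*}
\sup_s\|\rho(s)-g_{bs}\|_{L^1}\le C|b| .
\end{equation*}
Since $\tanh'(0)=1$ and $\tanh''(0)=0$, it follows that, uniformly in $s$,
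\begin{equation*}
\int(\partial_y^2v)^2\rho\,\d y=O(|b|),\qquad\int(\partial_yv)^3\rho\,\d y=1+O(|b|).
\end{equation*}
We let $\mcl R(b,z)$ be half of the quotient of these two functions.

\smallskip
\noindent Step 2. We express $\beta$ and $F'$ in terms of $b$.

By Cauchy's estimates, after decreasing $b_0$, the map $\mcl R(b,\cdot)$ is a contraction of the ball $\{\|z\|_\infty\le2/3\}$, uniformly in $b\in\Sigma_0$. Its fixed point $z_b$ is holomorphic in $b$, and $\|z_b\|_\infty\le C|b|$. Let $v_b$ be the corresponding solution of \eqref{e.backward}. The integral term in this equation is now $O(|b|^2)$ in $E^3$, so
\begin{equation*}
\partial_yv_b(0,0)=(P_b\sech^2)(0)+O(|b|^2)=1-b+O(|b|^2).
\end{equation*}
Decreasing $b_0$ again, we define two holomorphic functions on $\Sigma_0$ by
\begin{equation*}
\hat\beta(b)=\frac1{\partial_yv_b(0,0)},\qquad\hat M(b)=\frac{b^2}{\hat\beta(b)^4}\Big(1-2\int_0^1s\,z_b(s)\,\d s\Big).
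\end{equation*}
They satisfy
\begin{equation}\label{e.expansion}
\hat\beta(b)=1+b+O(|b|^2),\qquad\hat M(b)=b^2+O(|b|^3).
\end{equation}

By continuity $F(1)=1/4$, so the minimizer $\mu_1$ in \eqref{e.parisi2} is the Dirac mass at $0$. Weak continuity and Lemma~\ref{l.atom} then imply that $b_\beta\to0$ as $\beta\downarrow1$. By Proposition~\ref{p.optimal}(3), the rescaled distribution function of $\mu_\beta$ is a fixed point of $\mcl R(b_\beta,\cdot)$. It is bounded by $2/3$ by Lemma~\ref{l.atom}, so it equals $z_{b_\beta}$ for $\beta$ close to $1$. Since $G=0$ on $[0,b_\beta]$, we have $u_1(0,0)^2=\Gamma'(0)=\beta^{-2}$. Hence, for $\beta>1$ close to $1$,
\begin{equation*}
\beta=\hat\beta(b_\beta),\qquad M(\beta):=\beta^{-4}\int x^2\,\d\mu_\beta(x)=\hat M(b_\beta).
\end{equation*}
By \eqref{e.gradient}, we have $F'(\beta)=\frac\beta2(1-M(\beta))$.

\smallskip
\noindent Step 3. Conclusion.

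For small real $b>0$, the disc of center $b$ and radius $b/2$ is contained in $\Sigma_0$. Cauchy's estimates applied to the remainders in \eqref{e.expansion} give
\begin{equation*}
\hat\beta'=1+O(b),\qquad\hat\beta''=O(1),\qquad\hat M'=2b+O(b^2),\qquad\hat M''=2+O(b).
\end{equation*}
In particular $\hat\beta$ is invertible on a small interval $(0,b_1)$, and $M=\hat M\circ\hat\beta^{-1}$ for $\beta>1$ close to $1$. As $\beta\downarrow1$, we obtain $M\to0$ and
\begin{equation*}
M'=\frac{\hat M'}{\hat\beta'}\to0,\qquad M''=\frac{\hat M''\hat\beta'-\hat M'\hat\beta''}{(\hat\beta')^3}\to2 .
\end{equation*}
Therefore
\begin{equation*}
F''=\frac{1-M}2-\frac\beta2M'\to\frac12,\qquad F'''=-M'-\frac\beta2M''\to-1 .
\end{equation*}
On $(0,1)$, we have $F''=1/2$ and $F'''=0$. Since $F'$ is continuous and $F''$ has the same limit on both sides of $1$, the function $F$ is of class $C^2$ on $(0,+\infty)$.
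\end{proof}

\section{Interpretations of the main results}\label{s.interpretation}

\subsection{The two geometries}
The quadratic remainder alone already gives some regularity, without any information on the support. For the SK model at a fixed field, $\chi_\beta(x)=x^2/(4\beta^2)$. Applying Proposition~\ref{p.optimal}(1) at two inverse temperatures in a compact subset of $(0,+\infty)$ gives
\begin{equation*}
2c\|\mu_{\beta'}-\mu_\beta\|_*^2\le\int(\chi_\beta-\chi_{\beta'})\,\d(\mu_{\beta'}-\mu_\beta)\le C|\beta-\beta'|\,\|\mu_{\beta'}-\mu_\beta\|_* .
\end{equation*}
So the Parisi measure is a locally Lipschitz function of $\beta$ for the norm $\|\cdot\|_*$. This is the familiar fact that the dual of a strongly concave function has a Lipschitz gradient.

To go further, one has to let the support move. Identity \eqref{e.identity} isolates the effect of this motion. When the atoms are transported, the second variation of $J_\theta$ contains, in addition to the curvature of $-\psi$ along straight lines, the term
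\begin{equation*}
\sum_{j=1}^nm_j\,\dot x_j^2\,(\chi_\beta-\chi^{\mu_\theta})''(x_j).
\end{equation*}
At a general measure this term has no sign. At the Parisi measure it is nonnegative, because the dual optimizer $\chi^{\mu_\theta}$, shifted by a constant, touches $\chi_\beta$ from below on the support. It vanishes at the endpoints of a band, which is the marginal stability of the physics literature. Proposition~\ref{p.injective} shows that this marginality creates no singularity, since the curvature along straight lines is enough.

\subsection{Some conjectures}
The two statements below are not proved here. Theorem~\ref{t.main} says nothing about Parisi measures whose support has infinitely many components, or about how often the shape can change. We expect the following.

\begin{conjecture}
For every $\xi$ and $h$, the function $\beta\mapsto F(\beta,h)$ is real analytic outside a locally finite subset of $(0,+\infty)$.
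\end{conjecture}

Our results concern the limit $N\to+\infty$. By convexity, the first derivative of the averaged finite-volume free energy $F_N$ converges to $F'$, but this argument does not apply to the second derivative. Theorem~\ref{t.sk} provides a natural candidate for its limit.

\begin{conjecture}
For the SK model in zero field, $F_N''(\beta)\to F''(\beta)$ as $N\to+\infty$ for every $\beta>1$.
\end{conjecture}

\end{document}
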